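\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,geometry}
\newcommand{\CC}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\om}{\omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\la}{\lambda}
\newcommand{\db}{\bar\partial}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\sing}{\mathrm{sing}}
\newcommand{\XX}{\mathfrak X}
\newcommand{\RE}{\operatorname{Re}}
\newcommand{\vol}{\operatorname{vol}}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title{K\"ahler--Einstein metrics along the singular strata of klt varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

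\section{Introduction}

Let $X$ be a normal projective variety of dimension $n\ge 2$ with klt singularities, and let $L$ be an ample line bundle on $X$. A \emph{singular K\"ahler--Einstein metric} is a closed positive current $\om\in 2\pi c_1(L)$ with bounded local potentials, which restricts on $X_\reg$ to a K\"ahler metric with $\mathrm{Ric}\,\om=\kappa\,\om$. Such metrics were constructed in \cite{EGZ} when $K_X$ is ample or numerically trivial, and studied in \cite{BBEGZ} on Fano varieties.

The local potentials of $\om$ are continuous, so $\om$ can be restricted to any subvariety $Z\subset X$. When $Z$ lies in $X_\sing$, the current $\om|_Z$ satisfies no equation of its own, and there is no evident reason for it to be better than a current. We prove that it is a K\"ahler metric on a Zariski open set, whatever the singularities of $X$ along $Z$.

\begin{thma}
Let $\om$ be a singular K\"ahler--Einstein metric on $X$, let $Z\subset X$ be an irreducible subvariety, and let $m\ge0$ be an integer. Then $\om|_Z$ is a K\"ahler metric of class $C^m$ on a dense Zariski open subset of $Z_\reg$.
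\end{thma}

This metric is the one that $Z$ inherits from the Riemannian geometry of $X_\reg$. Let $d$ be the distance on $X$ obtained by completing $(X_\reg,\om)$, and let $d_Z$ be the distance of $\om|_Z$.

\begin{thmb}
For every point $z$ of a dense Zariski open subset of $Z_\reg$,
\[\lim_{Z\ni z'\to z}\ \frac{d(z,z')}{d_Z(z,z')}=1.\]
In particular, $C^1$ curves in this open set have the same length for $d$ and for $\om|_Z$.
\end{thmb}

By Noetherian induction we obtain, for each $m$, a finite algebraic stratification of $X$ such that $(X,d)$ induces a $C^m$ K\"ahler metric on every stratum. One cannot expect regularity on all of $Z_\reg$, since $\om|_Z$ may have cone points even when $X$ is a quotient of an abelian variety. Our open set depends on $m$. We do not know whether a single one works for all $m$, and we do not treat pairs with a nonzero boundary.

Let us compare with earlier work. For a klt pair, Guenancia \cite{Gue} described the metric along the boundary on the log smooth locus (see also \cite{JMR,GP}) and set aside the singular points of $X$. The metric space $(X,d)$ is now well understood: by Sz\'ekelyhidi \cite{Sz} and Guo--Song--Sturm \cite{GSS1}, it is a non-collapsed RCD space homeomorphic to $X$. Near a fixed point, in the smoothable case, the metric has a unique tangent cone \cite{DS}, which it approaches at a polynomial rate under further assumptions \cite{HS,CS,Zha}. Along a positive dimensional part of $X_\sing$, the regularity results we know of concern quotient singularities \cite{LT}. In Theorem A the transversal singularities may be non-isolated, may have moduli that vary along $Z$, and need not be isomorphic to their tangent cones.

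The difficulty is that one wants to differentiate the equation along $Z$, while in general no holomorphic vector field on $X$ is tangent to $Z$ and nonzero on it. This already happens for a family of cones over non-isomorphic cubic surfaces. A smooth vector field produces a Kodaira--Spencer term, which has to be bounded with respect to the unknown metric, at all scales.

We differentiate with respect to the \emph{constants} instead. If Theorem A fails, it fails along a Zariski dense sequence of points $z_i\in Z$, at scales $\tau_i\to0$. Sequences of numbers growing at most like a power of $\tau_i^{-1}$ form a non-Archimedean field $K$, and $(z_i)$ is a generic $K$-point of $Z$. Therefore $K$ has bounded derivations which kill the coefficients of the equations of $X$ and move this point in any direction. Such a derivation moves all points, all holomorphic functions and all holomorphic charts of $X$ simultaneously, at bounded relative speed, whatever their scale. Our main estimate, Theorem C in \S\ref{statement}, says that the K\"ahler--Einstein potential has bounded derivatives of all orders along this motion. It is proved by an iteration over scales, and uses neither K-stability nor the uniqueness of tangent cones.

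Several ingredients are borrowed. Section \ref{small} rests on the peak sections of \cite{DS,LS,Sz}. Lemma \ref{cone} is a version of results in \cite{HS,Chi}. The way we discard a neighborhood of the singular set is close to the non-concentration estimates of \cite{CS}. The field $K$ is Robinson's. Similar fields have been used for complex asymptotics in \cite{DHL}, and valuations have been used to construct Lipschitz stratifications in \cite{HY}.

\section{Singular K\"ahler--Einstein metrics at small scales}\label{small}

\subsection{Generalities}

We write $C,c$ for positive constants depending only on $(X,\om)$, and all radii are at most $1/C$. Balls, norms and volumes refer to $\om$, while $|x-y|$ is the distance in a projective embedding. We set $dd^c=i\partial\db$ and $\Delta=\mathrm{tr}_\om dd^c$.

\begin{theo}[{\cite[Corollary 1.2]{GSS1}}]
The completion of $(X_\reg,\om)$ is a compact non-collapsed $\mathrm{RCD}(\kappa,2n)$ space, homeomorphic to $X$.
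\end{theo}

We use the following consequences freely (see \cite{DG} and \cite[\S2]{Sz}). Balls have volume comparable to $r^{2n}$. The Poincar\'e inequality, the mean value inequality for subsolutions, and the gradient estimate for $\Delta w=\mathrm{const}$ hold on all balls. A bounded function which is harmonic off a closed set of zero capacity, such as $X_\sing$, is harmonic. In particular holomorphic functions and local potentials of $\om$ are locally Lipschitz, and $\om\ge c\,\om_{FS}$ (see also \cite{CC}).

The \emph{regularity radius} $\rho(x)$ is the supremum of the $r\le1$ such that $B(x,r)\subset X_\reg$ and $|\mathrm{Rm}|\le r^{-2}$ on $B(x,r)$. It is $1$-Lipschitz and vanishes on $X_\sing$. On $B(x,c\rho(x))$ there are holomorphic coordinates in which $\om$ is uniformly Euclidean, with scale invariant bounds on all derivatives. A \emph{blow-up} is a pointed Gromov--Hausdorff limit of $(X,r_i^{-1}d,x_i)$, where $r_i\to0$ and the $x_i$ are arbitrary. A tangent cone of a blow-up is again a blow-up.

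\begin{theo}[{\cite[\S4]{Sz}, in particular Propositions 23 and 26}]\label{sz}
\leavevmode
\begin{enumerate}
\item[(i)] There is $\eta>0$ such that $\rho(x)\ge\eta r$ whenever $r\le\eta$ and $B(x,r)$ is $\eta r$-close to a Euclidean ball.
\item[(ii)] Let $Y$ be a blow-up which is a cone and whose singular set has zero capacity. There are $\eta>0$ and $j_0$ with the following property. If $\ell\ge1/\eta$ is an integer and the ball of radius $1/\eta$ about $x$ in $(X,\sqrt\ell\,d)$ is $\eta$-close to the one about the vertex of $Y$, then for some $1\le j\le j_0$ there is $s\in H^0(X,L^{j\ell})$ with
\begin{equation}\label{peak}
\bigl|\,|s|-e^{-c_0j\ell\, d(x,\cdot)^2}\bigr|\le 1/10 .
\end{equation}
Here $|s|$ is the norm for the metric on $L$ with curvature $\om$, and $c_0>0$ is a universal constant.
\item[(iii)] A blow-up which is a cone and splits off $\R^{2n-2}$ is Euclidean.
\end{enumerate}
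\end{theo}

These statements allow moving base points, as is needed for iterated tangent cones. We recall why (iii) holds. Cones with boundary are excluded by \cite{BNS}. For $\CC^{n-1}\times\CC_\beta$, part (ii) leads to holomorphic coordinates on the approximating balls, which are therefore smooth. In these coordinates the logarithm of the volume density is almost pluriharmonic, and this forces $\beta=1$.

By (i), the regular set $Y_\reg$ of a blow-up is an open Ricci-flat K\"ahler manifold, on which the convergence is smooth.

\begin{lemm}\label{volume}
For $0<\theta<1$ one has $\vol\bigl(B(x,r)\cap\{\rho<\theta r\}\bigr)\le C\theta^{5/2}r^{2n}$. Consequently the singular set of every blow-up has zero capacity.
\end{lemm}

\begin{proof}
By (i), (iii) and compactness, there is $\eta>0$ such that $\rho(y)\ge\eta r'$ as soon as $r'\le\eta$ and $B(y,r')$ is $\eta r'$-close to the ball about the vertex of a cone splitting off $\R^{2n-2}$. So $\{\rho<\theta r\}$ lies in the $(2n-3)$-th quantitative stratum at scale $C\theta r$, and the estimate is that of \cite{ABS}. It passes to blow-ups, where cut-off functions of the limit of $\rho/r_i$ have energy $O(\theta^{1/2})$.
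\end{proof}

\subsection{Holomorphic functions on small balls}

\begin{lemm}\label{model}
For every $x\in X$ and $r\le1/C$ there are:
\begin{enumerate}
\item[(a)] a potential $\vp$ of $\om$ on $B(x,2r)$ with $|\vp|\le Cr^2$;
\item[(b)] a holomorphic map $F:B(x,2r)\to\CC^{N}$, $N\le C$, with $F(x)=0$, $|F|\le C$, and $|F|\ge1$ on $\{d(x,\cdot)=r\}$;
\item[(c)] an open set $U$ with $B(x,r)\subset U\subset B(x,Cr)$, and a finite proper holomorphic map $f$ of degree at most $C$ from $U$ to the unit ball of $\CC^n$, with $|f|\le d(x,\cdot)/r$.
\end{enumerate}
\end{lemm}

\begin{proof}
There is $j_1$ such that, for every $x$ and every $\ell\ge j_1$, a section satisfying \eqref{peak} exists with $j\le j_1$. Otherwise, blow up a sequence of counterexamples $(x_i,\ell_i)$ at scale $\ell_i^{-1/2}$, and take a tangent cone of the limit at its base point. Theorem \ref{sz}(ii) applies to this cone at a fixed multiple of $\ell_i$, which is a contradiction.

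We thus find a section $s_0$ of degree $\ell_0$ comparable to $r^{-2}$ with $1/2\le|s_0|\le2$ on $B(x,3r)$. The function $\vp=-\ell_0^{-1}\log|s_0|^2$ gives (a).

Let $d(x,y)=r$, and suppose for instance that $|s_0(x)|\le|s_0(y)|$. Take a section $s$ peaked at $x$, whose degree $j\ell_0$ is a bounded multiple of $\ell_0$, large enough that $|s(y)|\le1/5$. Then $g=s/s_0^j$ is bounded by $C$ on $B(x,3r)$, and $|g(y)|\le\frac29|g(x)|$ with $|g(x)|\ge c$. If $|s_0(x)|>|s_0(y)|$, use a section peaked at $y$. In both cases $|g-g(x)|\ge c$ on $B(y,cr)$ by the gradient estimate. A net of points $y$ gives (b).

Let $U'\subset B(x,r)$ be the component of $\{|F|<1\}$ containing $x$. The map $F$ from $U'$ to the unit ball is proper, and it is finite because small balls lie in affine open sets. Its image is an $n$-dimensional analytic cycle through $0$, of volume at most $C$ by the gradient estimate. By Bishop's compactness theorem, after a unitary change of coordinates, this cycle avoids $B'\times\partial B''$ for some product of balls $B'\times B''\subset\CC^n\times\CC^{N-n}$ inside the unit ball, centered at $0$ and of radii at least $c$. Composing $F$ with the projection to $B'$ gives (c), with $cr$ in place of $r$.
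\end{proof}

The open sets $U$ are Stein, so $U_\reg$ carries a complete K\"ahler metric and the $L^2$ estimates of \cite{Dem} apply on it. The Ricci term is absorbed by adding a fixed multiple of a bounded potential of $\om$ to the weight. Holomorphic functions on $U_\reg$ extend to $U$ by normality.

The next lemma uses the H\"older continuity of roots, as in \cite{GSS2}.

\begin{lemm}\label{holder}
Let $U\subset B(x,r)$, and let $f$ be a finite proper map of degree at most $C$ from $U$ to the unit ball of $\CC^n$, with $f(x)=0$. Then the component $U(\eta)$ of $\{|f|<\eta\}$ containing $x$ lies in $B(x,C\eta^cr)$.
\end{lemm}

\begin{proof}
Suppose that $U(\eta)\subset B(x,2r')$, and let $F$ be given by Lemma \ref{model}(b) at scale $r'$. On $U(\eta)$, each component $g$ of $F$ satisfies a monic equation $P(f,g)=0$ of bounded degree with bounded holomorphic coefficients. On $U(\theta\eta)$ we get $|P(0,g)|\le C\theta$. So $g$ takes its values in boundedly many discs of radius $C\theta^c$, and by connectedness $|F|\le C\theta^c$ on $U(\theta\eta)$. For a fixed small $\theta$ this gives $U(\theta\eta)\subset B(x,r')$. Now iterate.
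\end{proof}

\begin{coro}\label{poly}
Let $\sigma(x)=\min(1,\inf_{y\in X_\sing}|x-y|)$. Then
\[c|x-y|\le d(x,y)\le C|x-y|^c,\qquad c\,\sigma^C\le\rho\le C\sigma^c,\qquad \om\le C\sigma^{-C}\om_{FS}.\]
In particular the local potentials of $\om$ are H\"older continuous.
\end{coro}

\begin{proof}
By \L ojasiewicz's inequality, $x$ and $y$ are joined in $X$ by a path of Fubini--Study length at most $C|x-y|^c$. Lemma \ref{holder}, applied to finitely many local linear projections, then gives the upper bound on $d$, and hence the one on $\rho$. The upper bound on $\om$ is the Laplacian estimate of \cite{BBEGZ} and \cite[\S4.2]{Gue} on a resolution, combined with \L ojasiewicz's inequality. So $\om$ is Euclidean up to a factor $C\sigma^{-C}$ on a coordinate ball of radius $c\sigma^C$. The interior estimates of \cite{SW} depend polynomially on this factor, and give the lower bound on $\rho$.
\end{proof}

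\begin{lemm}\label{runge}
Let $\la,R\le1/C$, and let $h$ be holomorphic on $B(x,\la R)$ with $|h|\le1$. For every $M$ there is a holomorphic function $\tilde h$ on $B(x,R)$ such that
\[|\tilde h|\le C_M\la^{-C_M},\qquad |\tilde h-h|\le C_M\la^M\ \text{ on }B(x,\la^CR).\]
The exponent $C$ does not depend on $M$.
\end{lemm}

\begin{proof}
Take $U$ and $f$ from Lemma \ref{model}(c) at scale $2R$. By Lemma \ref{holder}, $U(\eta)\subset B(x,\la R)$ for $\eta=\la^{C}$. Let $\chi$ be a cut-off function of $|f|/\eta$ on $U(\eta)$, equal to $1$ where $|f|\le\eta/2$, and extended by zero. Consider the weight
\[\Psi=M'\log|f|^2+\log(1+|f|^2/\eta^2).\]
We have $i\partial\chi\wedge\db\chi\le C\,dd^c\Psi$, so we can solve $\db v=h\,\db\chi$ with $\int_U|v|^2e^{-\Psi}\le C_{M'}\eta^{-2M'}R^{2n}$. Set $\tilde h=\chi h-v$. Since $e^{-\Psi}\ge c\eta^2$, the mean value inequality gives the first bound. On $B(x,2\eta^2R)$ we have $\chi=1$ and $|f|\le\eta^2$, so the mean of $|v|^2$ on this ball is at most $C_{M'}\eta^{2M'-4n}$. This gives the second bound when $M'$ is large.
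\end{proof}

\begin{lemm}\label{lift}
Let $Y=\lim(X,r_i^{-1}d,x_i)$ be a blow-up, and let $g$ be locally Lipschitz on $Y$ and holomorphic on $Y_\reg$. For every $R$ there are holomorphic functions on $B(x_i,Rr_i)$ converging uniformly to $g$.
\end{lemm}

\begin{proof}
Cut off $g$ near the singular set, using Lemma \ref{volume}, and transplant it to $X$ by smooth convergence. After rescaling, the $\db$ of the resulting functions tends to $0$ in $L^2$. Correct them on the open sets $U$ of Lemma \ref{model}(c) at scale $2Rr_i$, with the bounded weight $\vp/r_i^2$ provided by Lemma \ref{model}(a). We get convergence in $L^2$, which is uniform by the gradient estimate.
\end{proof}

\subsection{Harmonic functions}

\begin{lemm}\label{cone}
Let $Y$ be a blow-up which is a cone, and let $w$ be a real homogeneous harmonic function on $Y$. If $w$ has degree less than $2$, or is pluriharmonic on $Y_\reg$, then it is the real part of a function as in Lemma \ref{lift}.
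\end{lemm}

\begin{proof}
Let $R$ be the distance to the vertex, and write $R\partial_R=\Theta+\bar\Theta$ with $\Theta$ of type $(1,0)$. The field $i(\Theta-\bar\Theta)$ is holomorphic and Killing. Harmonic functions are locally Lipschitz and the singular set has zero capacity. So this field acts skew-symmetrically on the finite dimensional space of harmonic functions of a given degree, and it preserves the pluriharmonic ones. We may therefore assume that $w$ is complex valued, with $\Theta w=\alpha w$ and $\bar\Theta w=\beta w$, where $\alpha,\beta$ are real and $\alpha+\beta$ is the degree.

Let $T$ be $w$ or $\db w$. It is locally bounded, and $\bar\nabla^*\bar\nabla T=\nabla^*\nabla T=0$ on $Y_\reg$ because the metric is Ricci-flat. Moreover $\nabla_{\bar\Theta}T=\beta_TT$, with $\beta_T=\beta$ and $\beta_T=\beta-1$ respectively. Caccioppoli's inequality and zero capacity show that $T$ has locally square integrable derivatives, and justify integration by parts. For a non-increasing cut-off function $\gamma(R^2)$ we obtain
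\[\int\gamma\,|\bar\nabla T|^2=c\,\beta_T\int|\gamma'|\,|T|^2 .\]
Hence either $\db w=0$ or $\beta\ge1$. In the same way, either $\partial w=0$ or $\alpha\ge1$. Also $\alpha,\beta\ge0$. So $w$ is holomorphic or antiholomorphic if $\alpha+\beta<2$. If $w$ is pluriharmonic and nonzero, then $\alpha\beta w=\Theta\bar\Theta w=0$, and the conclusion is the same.
\end{proof}

\begin{prop}\label{decay}
Let $H$ be a real harmonic function on $B(x,r)$ with $|H|\le1$. For $\ep>0$ and $0<\la\le1$, there is a holomorphic function $g$ on $B(x,\la r)$ with $|H-\RE g|\le C_\ep\la^{2-\ep}$.
\end{prop}

\begin{proof}
On a cone, expand a harmonic function bounded by $1$ on the unit ball into homogeneous terms. By orthogonality and the mean value inequality, the sum of the terms of degree at least $2$ is bounded by $C\theta^2$ on the ball of radius $\theta\le1/4$. Fix $\theta$ with $2C\theta^2\le\theta^{2-\ep}$.

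Call a scale $r'$ \emph{good} if $r'\le\eta^2$ and the Bishop--Gromov volume ratio at $x$ varies by at most $\eta$ between the radii $\eta r'$ and $r'/\eta$. If $\eta$ is small, every harmonic function bounded by $1$ on a ball $B(x,r')$ of good scale is within $\theta^{2-\ep}$ of some $\RE g$ on $B(x,\theta r')$. Indeed, a sequence of counterexamples would converge to a harmonic function on the unit ball of a cone \cite{DG}, contradicting Lemmas \ref{cone} and \ref{lift}.

Apply this successively at the scales $\theta^jr$. By monotonicity the number of these scales which are not good is bounded independently of $x$ and $r$. At such scales we take $g=0$.
\end{proof}

The last lemma of this section is a maximum principle for functions which are only known away from the singular set.

\begin{lemm}\label{max}
Let $A=8n+4$, let $\la\le1/C$, and set $G_j=\{p\in B(x,r):\rho(p)\ge\la^jr\}$. Let $w:G_{A+1}\to[-S,S]$ be any function and let $E>0$. Assume that on each ball $B(p,\la^{A+2}r)\subset G_{A+1}$, $w$ is within $E$ of a Lipschitz subharmonic function. Put $E'=\la^{-2A-4}E+\la S$.
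\begin{enumerate}
\item[(a)] On $G_2\cap B(x,r/4)$ one has $w\le C(\sup_{G_1}w_++E')$.
\item[(b)] If the local functions are harmonic, there is a harmonic function $H$ on $B(x,r/2)$ with $|H|\le S+CE$, such that $|w-H|\le CE'$ on $G_2\cap B(x,r/4)$.
\end{enumerate}
\end{lemm}

\begin{proof}
Cover $G_A\cap\bar B(x,r/2)$, with bounded overlap, by the quarters of balls $B_a$ of radius $\la^{A+2}r$, and let $w_a$ be the local functions. Let $\chi_a$ be a standard bump function equal to $1$ on $\frac14B_a$ and supported in $\frac12B_a$. Then $\tilde w=\max_a(w_a+3E\chi_a)$ satisfies $|\tilde w-w|\le CE$ and $\Delta\tilde w\ge-CE'/r^2$. In case (b) we glue by a partition of unity instead, and get $|\Delta\tilde w|\le CE'/r^2$. Put $S'=S+CE$.

Let $e$ be the capacitary potential in $B(x,r)$ of the set $P=\{\rho\le2\la^Ar\}\cap\bar B(x,r/2)$. By Lemma \ref{volume}, its energy is at most $C\la^{A/2}r^{2n-2}$, so the mean of $e^2$ is at most $C\la^{A/2}$. For $p\in G_2\cap B(x,r/4)$, the function $e$ is harmonic on $B(p,\la^2r/2)$. Hence $e(p)\le C\la^{A/4-2n}=C\la$.

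The function $(\tilde w-S'e)_+$ extends by zero across $P$, and its Laplacian on $B(x,r/2)$ is at least $-CE'/r^2$. By Lemma \ref{volume} its mean is at most $\sup_{G_1}w_++CE'$. The mean value inequality gives (a).

For (b), let $\chi$ be a Lipschitz cut-off function of $\rho$, equal to $1$ where $\rho\ge2\la^Ar$ and to $0$ where $\rho\le\la^Ar$. Let $H$ be harmonic on $B(x,r/2)$ with the boundary values of $\chi\tilde w$. The maximum principle on $B(x,r/2)\setminus P$ gives $|\chi\tilde w-H|\le2S'e+CE'$.
\end{proof}

\section{Derivations of an asymptotic field}

\subsection{The field}

Fix a sequence $\tau=(\tau_i)$ of positive numbers tending to $0$, and a non-principal ultrafilter on the indices. An \emph{internal} number, point, set or function is a sequence of such objects, considered for almost all $i$. For an internal complex number $a$, put
\[\|a\|=\lim_i|a_i|^{1/\log(1/\tau_i)}\in[0,\infty],\]
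the limit being taken along the ultrafilter. We say that $a$ is \emph{moderate} if $\|a\|<\infty$, \emph{negligible} if $\|a\|=0$, and \emph{small} if $0<\|a\|<1$.

We write $a\lesssim b$, or $a=O(b)$, if $\|a\|\le\|b\|$. For moderate non-negligible $b$, this means that $|a_i|\le\tau_i^{-\ep}|b_i|$ for every $\ep>0$ and almost all $i$. Constants thus play no role. Choosing almost maximal points shows the following:
\begin{equation}\label{sup}
\text{if $w$ is internal and $w(p)\lesssim b$ at each point of an internal set, then $\sup|w|\lesssim b$ on that set.}
\end{equation}
In the same way, an internal function which is moderate at each point is uniformly moderate. We shall also meet functions of internal points which are not themselves internal.

The moderate numbers modulo the negligible ones form an algebraically closed field $K$ with the ultrametric absolute value $\|\cdot\|$. A diagonal argument shows that $K$ is spherically complete. Any subfield on which $\|\cdot\|$ is trivial is contained in a maximal one $\tilde k$, which is a copy of the residue field. By Kaplansky's theorem \cite{Kap} (see also \cite{TW}), $K$ is then isomorphic over $\tilde k$ to the field of Hahn series $\tilde k((\tau^{\R}))$. Letting derivations act on the coefficients of these series, we get:

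\begin{lemm}\label{der}
Commuting derivations of $\tilde k$ extend to commuting derivations $D$ of $K$ with $\|Da\|\le\|a\|$ for all $a\in K$.
\end{lemm}

\subsection{Statement of the main estimate}\label{statement}

Let $X'\subset\CC^N$ be an affine open subset of $X$ on which $L$ is trivial and $\nu K_X$ has a generator $\Omega$, for some $\nu\ge1$. We can choose $\Omega$ and a potential $u$ of $\om$ on $X'$ so that
\begin{equation}\label{MA}
(dd^cu)^n=e^{-\kappa u}|\Omega|^{2/\nu}.
\end{equation}
If $\kappa\neq0$, we absorb a pluriharmonic function in $u$. If $\kappa=0$, then $K_X$ is torsion and we take $\Omega$ global. Let $k_0\subset\CC$ be a countable field which contains $\sqrt{-1}$ and over which $X'$ and $\Omega$ are defined. A derivation $D$ of $K$ is \emph{admissible} if it vanishes on $k_0$ and $\|Da\|\le\|a\|$ for all $a$.

From now on internal points of $X$ are bounded sequences in $X'$, and balls have small radii. Let $\XX$ be the set of internal points $p$ with $\|\rho(p)\|>0$. By Corollary \ref{poly} and \L ojasiewicz's inequality, modulo negligible errors these are the bounded $K$-points of $X'_\reg$. All derivatives of $u$ are moderate near such a point. By Lemma \ref{volume}, every ball $B(x,r)$ contains a point with $\rho\ge cr$, so it meets $\XX$.

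For an admissible $D$, the map
\[T_s=\exp(sD):K\to K[[s]]\]
is a ring homomorphism which is the identity on $k_0$. So for $p\in\XX$, $p_s=T_sp$ is a formal arc in $X$ through $p$, with velocity $Dp$. Regarding $s$ as a real variable, we can form the Taylor series $u(p_s)\in K[[s]]$.

\begin{thmc}
For every admissible derivation $D$ and every $p\in\XX$, we have $|Dp|_\om\lesssim1$, and all the coefficients of $u(p_s)$ are $\lesssim1$.
\end{thmc}

The point is that the bound does not deteriorate when $p$ is at distance $\tau^M$ from $X_\sing$, however large $M$ is.

\subsection{Polynomials}

A polynomial over $K$ has finitely many coefficients, so it can be represented by an internal polynomial of fixed degree. The next two lemmas show that polynomials suffice to describe small balls.

\begin{lemm}\label{pol}
Let $h$ be a moderate internal holomorphic function on $B(x,r)$, and let $\delta,M>0$. There is a polynomial $g$ over $K$ with $g-h\lesssim\tau^M$ on $B(x,\tau^\delta r)$. Its degree and the norms of its coefficients are bounded in terms of $\|r\|$, $\delta$, $M$ and $\|\sup|h|\|$.
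\end{lemm}

\begin{proof}
Let $\la=\tau^{\delta'}$ with $\delta'$ small compared with $\delta$ and with $-\log\|r\|$. Apply Lemma \ref{runge} with $R=r/\la,r/\la^2,\dots$, until the radius lies between $\la^2$ and $\la$. Then apply it once more, with $R$ a fixed constant. There are finitely many steps. Each approximation holds on a ball containing $B(x,\tau^\delta r)$, and can be made $O(\tau^M)$ while keeping the function moderate.

We end up with a moderate holomorphic function on a fixed neighborhood of $\lim x_i$ in $X'$. By Cartan's theorem and the open mapping theorem, it extends to a moderate function on a fixed ball of $\CC^N$. Since $|y-x|\le Cr$ on $B(x,r)$, a Taylor polynomial at $x$ of large enough degree does the job.
\end{proof}

\begin{lemm}\label{frame}
For each ball $B(x,r)$ and each $b>0$, there is a finite family of polynomials $g_j$ over $K$, with $g_j\lesssim1$ on $B(x,2r)$, having the following property. At each $p\in B(x,r)$ with $\rho(p)\ge\tau^br$, there is an $n$-tuple $g_I$ of these polynomials such that
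\[|\xi|_\om\lesssim\tau^{-Cb}\,r\,|dg_I(\xi)|\qquad\text{for all }\xi\in T_pX .\]
The constant $C$ depends only on $(X,\om)$, and $I$ can be chosen as an internal function of $p$.
\end{lemm}

\begin{proof}
Choose $0<\delta\le b$ such that $R=\tau^{-\delta}r$ is small. Apply Lemma \ref{runge}, with a fixed $M=M(X,\om)$, to good coordinates on $B(p,c\tau^br)$. We get functions of size $O(\tau^{-Cb})$ on $B(p,R)$, whose differentials at $p$ are close to those of the coordinates. By Lemma \ref{pol} we may replace them on $B(x,3r)$ by polynomials of degree at most $d_0$ with coefficients $O(\tau^{-M_0})$, where $d_0$ and $M_0$ do not depend on $p$.

Let $(g_j)$ be an orthonormal basis of the polynomials of degree at most $d_0$ for the Hermitian norm
\[r^{-2n}\int_{B(x,3r)}|g|^2+\tau^{2M_0}\sum|\text{coefficients of }g|^2 .\]
The $g_j$ have moderate coefficients and are bounded on $B(x,2r)$. The polynomials found above are combinations of the $g_j$ with coefficients $O(\tau^{-Cb})$. Hence $|\xi|_\om\lesssim\tau^{-Cb}r\max_j|dg_j(\xi)|$. By Cramer's rule, an $n$-tuple with maximal Jacobian at $p$ has the required property.
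\end{proof}

\subsection{Moving charts}

Let $p\in\XX$, and let $r$ be small with $\|r\|<\|\rho(p)\|$. The \emph{chart of radius $r$ at $p$} is obtained by dilating good coordinates at $p$. It is an internal holomorphic embedding $\psi$ of a ball $\{|\zeta|<\tau^{-\delta}\}\subset\CC^n$ into $X_\reg$, for some $\delta>0$. It satisfies $\psi(0)=p$, and $r^{-2}\psi^*\om$ is uniformly Euclidean with bounded derivatives.

We only evaluate at \emph{bounded} $\zeta$. We write $g=O_\infty(E)$ if $g$ and each of its $\zeta$-derivatives are $O(E)$ for bounded $\zeta$.

By Cauchy's estimates, a moderate holomorphic function $g$ on $\{|\zeta|<\tau^{-\delta}\}$ has an expansion $\sum a_\alpha\zeta^\alpha$ with
\[\|a_\alpha\|\to0,\qquad \max_\alpha\|a_\alpha\|=\bigl\|\sup\nolimits_{|\zeta|\le1}|g|\bigr\| .\]
It thus defines an element of the Tate algebra $K\langle\zeta\rangle$. Conversely, truncating an element of $K\langle\zeta\rangle$ at a degree which grows slowly with $i$ represents it by an internal holomorphic function. The error is negligible, together with all its derivatives, and we ignore such errors.

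An admissible $D$ acts on $K\langle\zeta\rangle$ through the coefficients, without increasing the norm. Put $\psi_s=T_s\psi$. Since $T_s$ is a continuous ring homomorphism fixing $k_0$, $\psi_s$ is a formal family of holomorphic maps into $X$, and
\begin{equation}\label{move}
T_s\bigl(\psi(\zeta)\bigr)=\psi_s(T_s\zeta),\qquad (T_sg)\circ\psi_s=T_s(g\circ\psi)
\end{equation}
for every polynomial $g$ over $K$. Here $T_sg$ is obtained by applying $T_s$ to the coefficients of $g$.

Write $\psi^*\Omega=j\,d\zeta^{\otimes\nu}$. As $\Omega$ is defined over $k_0$, we have $\psi_s^*\Omega=(T_sj)\,d\zeta^{\otimes\nu}$. By \eqref{MA}, $|j|$ is comparable to a constant. So the coefficients of $T_sj/j$ are $O_\infty(1)$.

Finally write $u\circ\psi_s=\sum s^lu_l$. The $u_l$ are internal smooth functions of $\zeta$. Pulling back \eqref{MA} by $\psi_s$ and taking logarithms, we find for $l\ge1$
\begin{equation}\label{lin}
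\Delta u_l+\kappa u_l=Q_l\bigl(\om^{-1}dd^cu_1,\dots,\om^{-1}dd^cu_{l-1}\bigr)+O_\infty(1),
\end{equation}
where $Q_l$ is a universal polynomial.

\section{Proof of Theorem C}

Fix an admissible derivation $D$. The functions that we have to estimate involve $D$, so they are not internal, and we cannot apply elliptic estimates to them directly. But each of them will be close to an internal (sub)harmonic function on every chart, by \eqref{move}. Each will also be close to an internal function on every set $G_{A+1}$, by Lemma \ref{frame}.

That internal function then satisfies the hypothesis of Lemma \ref{max}. Indeed, the best error on a ball is an internal function of its center, so \eqref{sup} makes the errors uniform.

\subsection{The velocity}

\begin{prop}\label{vel}
For all $p\in\XX$ one has $|Dp|_\om\lesssim1$.
\end{prop}

\begin{proof}
In a chart of radius $r'$, if $q=\psi(\zeta)$, then $Dq=(D\psi)(\zeta)+d\psi(D\zeta)$. So $Dq=V(q)+O(r')$, where $V$ is an internal holomorphic vector field on the chart.

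Next, let $B(x,r)$, $b$ and $g_I$ be as in Lemma \ref{frame}, and define an internal vector field $\hat V$ by $dg_I(\hat V)=-Dg_I$. Since $dg_I(Dq)+(Dg_I)(q)=D(g_I(q))=O(1)$, we have
\[Dq-\hat V(q)=O(\tau^{-Cb}r)\qquad\text{where }\rho\ge\tau^br .\]

Now fix $p$, let $\la=\tau^\delta$, and put
\[m_j=\sup\bigl\{\|\,|Dq|_\om\|:\ q\in B(p,\la^j),\ \rho(q)\ge\la^{j+1}\bigr\},\qquad j\ge1 .\]
The ambient coordinates of $Dq$ are $O(1)$, so $m_1\le\|\la\|^{-C}$ by Corollary \ref{poly}. We claim that
\[m_{j+1}\le\max(m_j,\|\la\|^{-C'})\]
for some $C'$ depending only on $(X,\om)$. Let $a>0$ be an internal number whose norm is the right-hand side. On $B(p,\la^j)$, with $b=(A+1)\delta$, consider
\[w=e^{\ep|\kappa|u}\bigl(1+|\hat V|^2/a^2\bigr)^\ep,\qquad 0<\ep<1/2 .\]
For holomorphic $V$, Bochner's formula gives $\Delta\log(1+|V|^2/a^2)\ge-|\kappa|$. So the same expression with $V$ in place of $\hat V$ is subharmonic, and Lemma \ref{max} applies to $w$ with $E\lesssim\la^{-C}/a$.

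If $C'$ is large, then $\la^{-2A-4}E\lesssim1$, and $w\lesssim1$ on $G_1$. Since $\hat V$ is uniformly moderate on $G_{A+1}$, we also have $\la S\lesssim1$ if $\ep$ is small enough. Lemma \ref{max}(a) gives $w\lesssim1$, that is $|\hat V|\lesssim a$, on $G_2\cap B(p,\la^j/4)$. The claim follows.

For large $j$ the point $p$ enters the definition of $m_j$. Hence $|Dp|_\om\lesssim\tau^{-C\delta}$, and $\delta$ is arbitrary.
\end{proof}

\subsection{Estimates in a chart}

For a formal series $g$ in $s$, let $[g]_l$ be its $l$-th coefficient and $\|g\|_k=\max_{l\le k}\|[g]_l\|$. For $h=\sum s^lh_l$, where the $h_l$ are finitely many polynomials over $K$, and for a ball $B$, put
\[W_h(p)=u(p_s)-\RE T_s\bigl(h(p)\bigr),\qquad \mathcal E_k(B)=\inf_h\ \sup_{p\in B\cap\XX}\|W_h(p)\|_k .\]
We prove by induction on $k$ the two statements
\[(\mathrm I_k)\quad\|u(p_s)\|_k\le1\ \text{ for all }p\in\XX,\qquad\qquad(\mathrm{II}_k)\quad\mathcal E_k(B(x,r))\le\|r\|^2\ \text{ for all balls}.\]
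Statement $(\mathrm I_0)$ is clear, and $(\mathrm{II}_{-1})$ is empty. The first lemma compares two choices of $h$.

\begin{lemm}\label{comp}
If $\|\RE T_s(h(p))\|_k\le\|E\|$ on $B(x,r)\cap\XX$, then $dh_l=O(E/r)$ on $B(x,2^{-k-1}r)$ for all $l\le k$. In particular these $h_l$ are constant up to $O(E)$ on that ball.
\end{lemm}

\begin{proof}
Suppose that $h_0,\dots,h_{l-1}$ are constant up to $O(E)$. Since $D$ is bounded, $[\RE T_s(h(p))]_l=\RE h_l(p)+\mathrm{const}+O(E)$. Thus $\RE h_l$ is constant up to $O(E)$ at the points of $\XX$. The same holds at all points, because $h_l$ has a moderate Lipschitz constant and $\XX$ meets every small ball. The gradient estimate and the Cauchy--Riemann equations bound $dh_l$ on the half ball.
\end{proof}

Given a chart $\psi$ and a family $h$, put
\[\vp(s,\zeta)=u\circ\psi_s-\RE T_s(h\circ\psi)=\sum s^l\vp_l .\]
Then $dd^c\vp_l=dd^cu_l$, and by \eqref{move}
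\begin{equation}\label{Wphi}
W_h(\psi(\zeta))=\vp(s,T_s\zeta).
\end{equation}

\begin{lemm}\label{chart}
Assume $(\mathrm I_k)$ and $(\mathrm{II}_{k-1})$. Let $\psi$ be a chart of radius $r$, let $E\gtrsim r^2$, and let $l\le k$.
\begin{enumerate}
\item[(a)] $u_l$ and $\Delta u_l$ are $O_\infty(1)$.
\item[(b)] If $\|W_h\|_{l-1}\le\|E\|$ on the chart, then $[W_h]_l=\vp_l+O(E)$ there.
\item[(c)] If $\|W_h\|_l\le\|E\|$ on the chart, then $\vp_l=O_\infty(E)$.
\end{enumerate}
\end{lemm}

\begin{proof}
We argue by induction on $l$. The coefficients of $T_s\zeta$ are $O(1)$. So (b) follows from \eqref{Wphi} and from (c) for smaller indices. With $h=0$ and $E=1$, it gives $u_l=O(1)$.

By $(\mathrm{II}_{k-1})$, for each $\ep>0$ some $h$ satisfies $\|W_h\|_{k-1}\le\|\tau^{-\ep}r^2\|$ on the chart. Then (c) gives $dd^cu_j=O_\infty(\tau^{-\ep}r^2)$ for $j<l$, in the coordinates $\zeta$. Letting $\ep\to0$, we see that the right-hand side of \eqref{lin} is $O_\infty(1)$. For $l=0$ we simply have $\Delta u_0=n$.

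The operator $r^2\Delta$ is uniformly elliptic with bounded smooth coefficients, so interior estimates give (a). Finally, under the assumption of (c), $\vp_l=O(E)$ by (b) and $r^2\Delta\vp_l=O_\infty(r^2)$ by (a). Interior estimates give (c).
\end{proof}

\subsection{Approximation by a harmonic function}

\begin{prop}\label{weyl}
Assume $(\mathrm I_k)$ and $(\mathrm{II}_{k-1})$. Let $r^2\lesssim E\lesssim S$ be moderate, and suppose that $\|W_h\|_{k-1}\le\|E\|$ and $\|W_h\|_k\le\|S\|$ on $B(x,2r)\cap\XX$. For every $\ep>0$ there are a constant $c_1>0$ and an internal harmonic function $H\lesssim S$ on $B(x,c_1r)$ such that
\[[W_h]_k-H\lesssim\tau^{-\ep}E\qquad\text{on }B(x,c_1r)\cap\XX .\]
\end{prop}

\begin{proof}
Write $W=[W_h]_k$. We may assume that $S\gtrsim\tau^{-\ep}E$, since otherwise $H=0$ works.

\emph{Step 1.} Consider a chart centered in $B(x,r)$, of radius $r'$ with $\|r'\|<\|r\|$. By Lemma \ref{chart}, $W=\vp_k+O(E)$ and $\Delta\vp_k=O(1)$ there. Solving a Dirichlet problem, we see that $W$ is within $O(E)$ of an internal harmonic function on the ball of radius $r'$.

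\emph{Step 2.} Let $B(y,r')\subset B(x,r)$ and $b>0$. We claim that on $B(y,r')\cap\{\rho\ge\tau^br'\}$ there is an internal function $\hat W$ with $W-\hat W=O(\tau^{-C_kb}E)$, where $C_k$ depends only on $k$ and $(X,\om)$.

Take $g_I$ from Lemma \ref{frame}. Let $\hat p_s$ be the formal arc in $X$ through $p$ defined by $(T_sg_I)(\hat p_s)=g_I(p)$, and set
\[\hat W(p)=\bigl[u(\hat p_s)-\RE\,(T_sh)(\hat p_s)\bigr]_k .\]
This involves $D$ only through finitely many elements of $K$, namely the derivatives of the coefficients of the $g_j$ and of $h$. Once representatives of these are fixed, $\hat W$ is internal.

In the chart of radius $\tau^{2b}r'$ at $p$, write $\hat p_s=\psi_s(\hat\zeta_s)$. By \eqref{move}, $T_s(g_I\circ\psi)(\hat\zeta_s)=g_I(p)$. The series $g_I\circ\psi$ has coefficients $O(1)$, and the inverse of its differential at $0$ is $O(\tau^{-Cb})$. So the first $k$ coefficients of $\hat\zeta_s$ are $O(\tau^{-C_kb})$. By Lemma \ref{chart}(c),
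\[\hat W(p)=[\vp(s,\hat\zeta_s)]_k=\vp_k(0)+O(\tau^{-C_kb}E).\]
Since $W(p)=\vp_k(0)+O(E)$, the claim follows.

\emph{Step 3.} Let $\la=\tau^\delta$ and $E_1=\tau^{-\ep}E$. If $\delta$ is small enough, Steps 1 and 2 allow us to apply Lemma \ref{max} on every ball contained in $B(x,r)$, with $E'\lesssim E_1+\la S$. Part (b) gives a harmonic function $H_1\lesssim S$ on $B(x,r/2)$, such that $W'=W-H_1$ is $O(E_1+\la S)$ on $G_2\cap B(x,r/4)$.

We show that this bound holds at every $p\in B(x,r/8)\cap\XX$. Put $r_j=\la^jr/8$ and
\[m_j=\sup\{\|W'(q)\|:\ q\in B(p,r_j),\ \rho(q)\ge\la r_j\},\qquad j\ge0 .\]
We know that $m_0\le\|E_1+\la S\|$. The function $W'$ is $O(S)$ and has the properties of Steps 1 and 2. Lemma \ref{max}(a), applied on $B(p,r_j)$ to $\pm(\hat W-H_1)$, gives $m_{j+1}\le\max(m_j,\|E_1+\la S\|)$. For large $j$ the point $p$ enters the definition of $m_j$, which proves the bound.

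Step 3 used only the bound $W\lesssim S$ and the properties in Steps 1 and 2. We may therefore repeat it with $W'$ on $B(x,r/8)$, and with $E_1+\la S$ in place of $S$. After finitely many repetitions $\la^jS\lesssim E_1$, and $H=H_1+\dots+H_j$ is the required function.
\end{proof}

\subsection{End of the proof}

\subsubsection*{$(\mathrm I_k)$ and $(\mathrm{II}_{k-1})$ imply $(\mathrm{II}_k)$}
We claim that for all small $r$ and $\la$,
\begin{equation}\label{rec}
\mathcal E_k(B(x,\la r))\le\max\bigl(\|\la\|^2\,\mathcal E_k(B(x,r)),\ \|r\|^2\bigr).
\end{equation}
Fix $\ep>0$ small and put $E=\tau^{-\ep}r^2$. Let $S\gtrsim E$ with $\|S\|>\mathcal E_k(B(x,r))$. On $B(x,r)\cap\XX$, choose $h'$ with $\|W_{h'}\|_k\le\|S\|$, and use $(\mathrm{II}_{k-1})$ to choose $h$ with $\|W_h\|_{k-1}\le\|E\|$.

By Lemma \ref{comp}, $h_l-h'_l$ is constant up to $O(S)$ on $B(x,2^{-k}r)$ for $l<k$. If we replace $h_k$ by $h'_k$ plus a suitable constant, we therefore also have $\|W_h\|_k\le\|S\|$ on that ball. Let $H$ be given by Proposition \ref{weyl}.

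By Proposition \ref{decay} on $B(x,\tau^{-\ep}\la r)$ and by Lemma \ref{pol}, there is a polynomial $g$ with $H-\RE g\lesssim\tau^{-2\ep}\la^2S$ on $B(x,\la r)$. Adding $g$ to $h_k$, we obtain
\[\|W_h\|_k\le\|\tau^{-2\ep}(\la^2S+r^2)\|\qquad\text{on }B(x,\la r)\cap\XX .\]
Taking the infimum over $S$ and letting $\ep\to0$ gives \eqref{rec}.

Now let $r$ be small and $\la=r^{1/j}$. By $(\mathrm I_k)$, $\mathcal E_k(B(x,\la))\le1$. Iterating \eqref{rec} yields $\mathcal E_k(B(x,r))\le\|r\|^{2-2/j}$. Letting $j\to\infty$ proves $(\mathrm{II}_k)$.

\subsubsection*{$(\mathrm I_k)$ and $(\mathrm{II}_k)$ imply $(\mathrm I_{k+1})$}
Let $p\in\XX$ and $\xi=Dp$. The velocity of the arc $p_s$ is $\xi_s=T_s\xi$, so that $\frac d{ds}u(p_s)=2\RE\,\partial u(\xi_s)$. By Proposition \ref{vel}, $|\xi|_\om\lesssim1$.

Fix $\delta>0$ and put $r_j=\tau^{j\delta}$. Let $h^0=0$, and for $j\ge1$ choose $h^j$ with $\|W_{h^j}\|_k\le\|\tau^{-\delta}r_j^2\|$ on $B(p,r_j)\cap\XX$. Lemma \ref{comp}, applied to $h^{j+1}-h^j$ on $B(p,r_{j+1})$, gives
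\[|d(h^{j+1}_l-h^j_l)|(p)\lesssim\tau^{-\delta}r_j^2/r_{j+1}\lesssim\tau^{-2\delta}\qquad(l\le k).\]
Hence $dh^j_l(\xi)=O(\tau^{-2\delta})$ for all $j$ and all $l\le k$.

For large $j$ there is a chart $\psi$ of radius $r_{j+1}$ at $p$. Write $\xi=d\psi(v)$, with $v=O(1/r_{j+1})$. Then $\xi_s=d\psi_s(T_sv)$ at $\zeta=0$, and with $h=h^j$ we have
\[\partial u(\xi_s)=\partial\vp(s,0)(T_sv)+\tfrac12T_s\bigl(dh(\xi)\bigr).\]
Up to order $k$, the coefficients of the first term are $O(\tau^{-\delta}r_j^2/r_{j+1})$ by Lemma \ref{chart}(c), and those of the second term are $O(\tau^{-2\delta})$. Thus $\|u(p_s)\|_{k+1}\le\|\tau\|^{-2\delta}$. As $\delta$ is arbitrary, $(\mathrm I_{k+1})$ holds. This ends the proof of Theorem C. \qed

\section{Proof of Theorems A and B}

\subsection{Moving a generic point}\label{generic}

The variety $X$ is covered by finitely many open sets $X''$, each relatively compact in some $X'$ as in \S\ref{statement}. So it suffices to work in one of them. We may assume that $\dim Z\ge1$, and we enlarge $k_0$ so that $Z$ is defined over it. Choose $\dim Z$ ambient coordinates $t=(t_j)$ which are \'etale on a dense Zariski open subset $Z'$ of $Z_\reg\cap X'$. Enumerate the nonzero elements $P_1,P_2,\dots$ of $k_0[Z\cap X']$.

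Suppose that we are given points $z_i\in Z'\cap X''$ and numbers $\tau_i\to0$ such that
\begin{equation}\label{gen}
|P_j(z_i)|\ge\tau_i^{1/i}\qquad\text{for }j\le i .
\end{equation}
Then $z=(z_i)$ is a $K$-point of $Z$. The field $k_0(z)$ is isomorphic to $k_0(Z)$, and $\|\cdot\|$ is trivial on it. Choose $\tilde k\supset k_0(z)$, and complete $t(z)$ to a transcendence basis of $\tilde k$ over $k_0$. Lemma \ref{der} provides commuting admissible derivations $D_j$ with $D_jt_l(z)=\delta_{jl}$.

For a vector $w$ over $K$ with $\|w\|<1$, the series
\[T_w=\sum_\alpha w^\alpha D^\alpha/\alpha!\]
converges. It defines a ring homomorphism of $K$ over $k_0$ with $\|T_wa-a\|\le\|w\|\,\|a\|$. So $T_w$ is an isometry, and it is onto because $K$ is complete. In particular it preserves $Z$ and $\XX$. By \eqref{gen}, $t$ is a coordinate system on a neighborhood of $z$ whose radius has norm $1$. Therefore $T_wz$ is the point of $Z$ near $z$ with coordinates $t(z)+w$.

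For any $M$ there is $p\in\XX$ with $|p-z|\lesssim\tau^M$. Then $|T_wp-T_wz|\lesssim\tau^M$, and by Corollary \ref{poly}
\begin{equation}\label{near}
d(T_wp,T_wz)+|u(T_wp)-u(T_wz)|\lesssim\tau^{cM}.
\end{equation}

Similarly, for any admissible $D$, the series $T_s=\exp(sD)$ converges when $s\in K$ and $\|s\|<1$, and \eqref{near} holds for it. Consider the path $s\mapsto T_sp$ for real $s$ with $|s|\le C\tau$. Truncate the series at a high order, and project the resulting polynomial curve to $X_\reg$. This represents the path by an internal smooth curve, up to an error in $C^l$ which is as high a power of $\tau$ as we like, for any given $l$.

At a time $s_0$, the Taylor series of the path is $\exp(sD')(T_{s_0}p)$, where $D'=T_{s_0}DT_{s_0}^{-1}$ is again admissible. Theorem C and \eqref{sup} therefore give, for every $l$,
\begin{equation}\label{path}
\sup_{|s|\le C\tau}\Bigl|\frac{d^l}{ds^l}\,u(T_sp)\Bigr|\lesssim1 .
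\end{equation}

\subsection{Proof of Theorem A}

Since $\om\ge c\,\om_{FS}$ and $m$ is arbitrary, it is enough to prove the following: the set $\Sigma$ of points of $Z'\cap X''$ near which $u|_Z$ is not of class $C^m$ is not Zariski dense in $Z$.

Let $\delta^{m+1}_w$ denote the difference operator of order $m+1$ with step $w$, in the coordinates $t$. Suppose that a continuous function satisfies $|\delta^{m+1}_{he}u|\le h^{m+1/2}$ near a point, for all small $h>0$ and all real coordinate directions $e$. Then it is of class $C^m$ near that point, by the description of H\"older spaces through differences in the coordinate directions \cite[\S2.5.13]{Tri}.

Assume that $\Sigma$ is Zariski dense. For each $i$, pick a point of $\Sigma$ at which $P_1,\dots,P_i$ do not vanish. Arbitrarily close to it we find a point $z_i$, a real coordinate direction $e_i$ and an arbitrarily small $\tau_i$ with
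\begin{equation}\label{bad}
|\delta^{m+1}_{\tau_ie_i}u(z_i)|>\tau_i^{m+1/2}.
\end{equation}
We can thus arrange that \eqref{gen} holds. Along the ultrafilter $e_i$ is a constant vector $e$, whose entries lie in $k_0$.

Apply \S\ref{generic} with $D=\sum e_jD_j$, for which $T_s=T_{se}$. By \eqref{path}, the difference of order $m+1$ and step $\tau$ of the function $s\mapsto u(T_sp)$ is $O(\tau^{m+1})$. By \eqref{near} with $M$ large, the same is true of $s\mapsto u(T_sz)$. This contradicts \eqref{bad}. \qed

\subsection{Proof of Theorem B}

By Theorem A we may shrink $Z'$ so that $u|_Z$ is of class $C^4$ on $Z'\cap X''$.

\subsubsection*{The upper bound}
Suppose that the points $z$ at which $\limsup d(z,z')/d_Z(z,z')>1$ are Zariski dense. Choose such points $z_i$, at which $P_1,\dots,P_i$ do not vanish. Then choose $z'_i$ very close to $z_i$, and put $\tau_i=|t(z'_i)-t(z_i)|$. We can arrange that \eqref{gen} holds, that the $C^4$ norm of $u|_Z$ is at most $\tau_i^{-1/i}$ on the coordinate ball of radius $\tau_i^{1/i}$ about $z_i$, and that
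\begin{equation}\label{bad2}
d(z_i,z_i')\ge(1+\tau_i^{1/i})\,d_Z(z_i,z_i').
\end{equation}
Write $t(z')=t(z)+\tau e$. Then $d_Z(z,z')=\tau|e|_Z+O(\tau^2)$, where $|\cdot|_Z$ is the norm of $\om|_Z$ at $z$.

Take $p$ as in \eqref{near} with $M$ large, and consider the path $T_{se}p$ for $0\le s\le\tau$. Its velocity at $q=T_{s_0e}p$ is $D'q$, where
\[D'=\sum e_j\,T_{s_0e}D_jT_{s_0e}^{-1}.\]
The derivation $D'$ is admissible, and $D't(y)=e$ at the point $y=T_{s_0e}z$.

The map $s\mapsto\exp(sD')q$ is holomorphic in $s$. So the Laplacian at $s=0$ of $u(\exp(sD')q)$ is $2|D'q|^2_\om$. By \eqref{path} for $D'$ and $iD'$, this Laplacian is computed up to $O(\tau)$ by second differences of step $\tau$. The same is true with $y$ in place of $q$, by the $C^4$ bound, and there the Laplacian is $2|e|_Z^2+O(\tau)$. Comparing the two by \eqref{near}, we get $|D'q|_\om=|e|_Z+O(\tau)$.

The path therefore has length $\tau|e|_Z+O(\tau^2)$, and its ends are within $O(\tau^{cM})$ of $z$ and $z'$. This contradicts \eqref{bad2}.

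\subsubsection*{The lower bound}
Let $z\in Z'\cap X''$ be a point where the upper bound holds. Center the coordinates $t$ at $z$, and make them orthonormal there. Let $r_i\to0$. After passing to a subsequence, $(X,r_i^{-1}d,z)$ converges to a cone $Y$, with radius function $R$.

Let $\vp_i$ be the potentials of Lemma \ref{model}(a) on $B(z,8r_i)$. By the gradient estimate, a subsequence of $\vp_i/r_i^2$ converges locally uniformly, and the limit differs from $R^2/2$ by a function $w$ which is pluriharmonic on $Y_\reg$. The homogeneous components of $w$ are pluriharmonic as well. Lemmas \ref{cone} and \ref{lift} and a diagonal argument give holomorphic functions $g_i$ with
\[d(z,\cdot)^2/2=\vp_i-\RE g_i+o(r_i^2)\qquad\text{on }B(z,3r_i).\]

By the upper bound, this ball contains $\{|t|<2r_i\}\subset Z$. On this set $\vp_i-|t|^2/2$ is pluriharmonic up to $o(r_i^2)$, because $u|_Z$ is $C^2$. Hence
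\[d(z,\cdot)^2-|t|^2=H_i+o(r_i^2)\qquad\text{on }\{|t|<2r_i\},\]
with $H_i$ pluriharmonic. We have $H_i(z)=o(r_i^2)$, and $H_i\le o(r_i^2)$ by the upper bound. Harnack's inequality gives $H_i=o(r_i^2)$ on $\{|t|\le r_i\}$. As the sequence $r_i$ was arbitrary, $d(z,z')/|t(z')|\to1$, which is the desired limit.

Finally, along a $C^1$ curve in the resulting open set, the metric derivative for $d$ exists everywhere and equals the speed for $\om|_Z$. So the two lengths agree. \qed

\begin{thebibliography}{BBEGZ}
\bibitem[ABS]{ABS} G. Antonelli, E. Bru\`e, D. Semola, \emph{Volume bounds for the quantitative singular strata of non collapsed RCD metric measure spaces}, Anal. Geom. Metr. Spaces 7 (2019).
\bibitem[BBEGZ]{BBEGZ} R. Berman, S. Boucksom, P. Eyssidieux, V. Guedj, A. Zeriahi, \emph{K\"ahler--Einstein metrics and the K\"ahler--Ricci flow on log Fano varieties}, J. Reine Angew. Math. 751 (2019).
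\bibitem[BNS]{BNS} E. Bru\`e, A. Naber, D. Semola, \emph{Boundary regularity and stability for spaces with Ricci bounded below}, Invent. Math. 228 (2022).
\bibitem[CC+]{CC} Y. Chen, S.-K. Chiu, M. Hallgren, G. Sz\'ekelyhidi, T. D. T\^o, F. Tong, \emph{On K\"ahler--Einstein currents}, arXiv:2502.09825.
\bibitem[Chi]{Chi} S.-K. Chiu, \emph{Subquadratic harmonic functions on Calabi--Yau manifolds with maximal volume growth}, arXiv:1905.12965.
\bibitem[CS]{CS} S.-K. Chiu, G. Sz\'ekelyhidi, \emph{Higher regularity for singular K\"ahler--Einstein metrics}, arXiv:2202.11083.
\bibitem[Dem]{Dem} J.-P. Demailly, \emph{Estimations $L^2$ pour l'op\'erateur $\db$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete}, Ann. Sci. \'Ec. Norm. Sup. 15 (1982).
\bibitem[DG]{DG} G. De Philippis, N. Gigli, \emph{From volume cone to metric cone in the nonsmooth setting}, Geom. Funct. Anal. 26 (2016); \emph{Non-collapsed spaces with Ricci curvature bounded from below}, J. \'Ec. polytech. Math. 5 (2018).
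\bibitem[DHL]{DHL} A. Ducros, E. Hrushovski, F. Loeser, \emph{Non-Archimedean integrals as limits of complex integrals}, Duke Math. J. 172 (2023).
\bibitem[DS]{DS} S. Donaldson, S. Sun, \emph{Gromov--Hausdorff limits of K\"ahler manifolds and algebraic geometry}, I and II, arXiv:1206.2609 and arXiv:1507.05082.
\bibitem[EGZ]{EGZ} P. Eyssidieux, V. Guedj, A. Zeriahi, \emph{Singular K\"ahler--Einstein metrics}, J. Amer. Math. Soc. 22 (2009).
\bibitem[GP]{GP} H. Guenancia, M. P\u aun, \emph{Conic singularities metrics with prescribed Ricci curvature: general cone angles along normal crossing divisors}, J. Differential Geom. 103 (2016).
\bibitem[GSS1]{GSS1} B. Guo, J. Song, J. Sturm, \emph{Ricci entropy, RCD structures and K\"ahler spaces}, arXiv:2609.28986.
\bibitem[GSS2]{GSS2} B. Guo, J. Song, J. Sturm, \emph{Geometric H\"older estimates for complex Monge--Amp\`ere equations}, arXiv:2609.28982.
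\bibitem[Gue]{Gue} H. Guenancia, \emph{K\"ahler--Einstein metrics with cone singularities on klt pairs}, Internat. J. Math. 24 (2013).
\bibitem[HS]{HS} H.-J. Hein, S. Sun, \emph{Calabi--Yau manifolds with isolated conical singularities}, Publ. Math. IH\'ES 126 (2017).
\bibitem[HY]{HY} I. Halupczok, Y. Yin, \emph{Lipschitz stratifications in power-bounded o-minimal fields}, J. Eur. Math. Soc. 20 (2018).
\bibitem[JMR]{JMR} T. Jeffres, R. Mazzeo, Y. Rubinstein, \emph{K\"ahler--Einstein metrics with edge singularities}, Ann. of Math. 183 (2016).
\bibitem[Kap]{Kap} I. Kaplansky, \emph{Maximal fields with valuations}, Duke Math. J. 9 (1942).
\bibitem[LS]{LS} G. Liu, G. Sz\'ekelyhidi, \emph{Gromov--Hausdorff limits of K\"ahler manifolds with Ricci curvature bounded below}, arXiv:1804.08567.
\bibitem[LT]{LT} C. Li, G. Tian, \emph{Orbifold regularity of weak K\"ahler--Einstein metrics}, Contemp. Math. 735 (2019).
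\bibitem[SW]{SW} M. Sherman, B. Weinkove, \emph{Interior derivative estimates for the K\"ahler--Ricci flow}, Pacific J. Math. 257 (2012).
\bibitem[Sz]{Sz} G. Sz\'ekelyhidi, \emph{Singular K\"ahler--Einstein metrics and RCD spaces}, arXiv:2408.10747.
\bibitem[Tri]{Tri} H. Triebel, \emph{Theory of function spaces}, Birkh\"auser, 1983.
\bibitem[TW]{TW} T. Todorov, R. Wolf, \emph{Hahn field representation of A. Robinson's asymptotic numbers}, in Nonlinear algebraic analysis and applications, Cambridge Sci. Publ., 2004.
\bibitem[Zha]{Zha} J. Zhang, \emph{On polynomial convergence to tangent cones for singular K\"ahler--Einstein metrics}, arXiv:2407.07382.
\end{thebibliography}

\end{document}
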